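# The exponent of the Frobenius problem is exponential in the number of coins

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kannan showed that the Frobenius number of $n$ coins with $L$ bits can be computed in time $(nL)^{n^{O(n)}}$. We show that the problem is W[1]-hard in $n$ and that, under the Exponential Time Hypothesis, the best exponent of $L$ is $2^{\Theta(n)}$. The upper bound comes from a new unconditional algorithm, which computes every $s$-Frobenius number with the same exponent. For parametric integer programming in $d$ variables, we place the exponent between $\Omega(2^d)$ and $O(d2^d)$. We also prove an unconditional analogue for the structure of the set of non-representable integers. Finally, we answer a question of Nguyen and Pak by showing that the $s$-Frobenius problem with $s$ in the input is NP-complete for a fixed number of coins.

## 1. Introduction

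Let $a=(a_1,\dots,a_n)$, $n\ge2$, be positive integers with greatest common divisor 1, called *coins*. Let $L$ be the bit length of the largest coin, and let $\mathbb N=\{0,1,\dots\}$. Put

$$\rho_a(b)=\#\{x\in\mathbb N^n: a\cdot x=b\},\qquad F_s(a)=\max\{b\in\mathbb Z:\rho_a(b)<s\},$$

and $G_s(a)=\{b\in\mathbb N:\rho_a(b)<s\}$. Thus $F_1$ is the Frobenius number and $F_s$ is the $s$-Frobenius number.

Aliev, Henk and Linke [AHL] bound $F_s$ and its matrix analogue through covering radii. They give two motivations: Frobenius numbers remain difficult to compute even for fixed $n$, and the set of feasible right-hand sides is poorly understood. This paper quantifies both difficulties.

### Previous results

Kannan [K2] proved that $F_1(a)$ can be computed in time $(nL)^{n^{O(n)}}$; see also [CMNS, Theorem 2.1]. Barvinok and Woods [BW] gave another polynomial algorithm for fixed $n$. Aliev, De Loera and Louveaux [ADL] extended this to $F_s$ for fixed $n$ and $s$.

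More generally, *parametric integer programming* asks whether

$$\forall t\in\mathcal Q\cap\mathbb Z^{d'}\ \ \exists x\in\mathbb Z^d:\quad Ax\le A't+c,\tag{PIP}$$

where $\mathcal Q$ is a rational polytope and $A,A',c$ are integral. Kannan [K1] and Eisenbrand and Shmonin [ES] solve this in polynomial time in fixed dimension. Later algorithms for covering radii and for such sentences [CMNS, BERW] avoid the doubly exponential dependence on the dimension, but they are only pseudopolynomial.

For unbounded $n$, the Frobenius problem is NP-hard [RA] and in fact $\Sigma_2^P$-complete [Mat, Rot]. These results leave open an algorithm with running time $f(n)L^{O(1)}$, which is what Lenstra [Len] achieves for deciding whether one given number is representable. To my knowledge, it was not known that the exponent of $L$ must grow with $n$ at all.

### New results

Throughout, $f$ is a computable function that may change from line to line. Implied constants in exponents are absolute. ETH is the Exponential Time Hypothesis.

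Let $\omega_s(n)$ be the infimum of all $\omega$ such that $F_s$ can be computed in time $O(L^\omega)$ on inputs with at most $n$ coins.

**Theorem 1.**

- (a) $F_s(a)$ can be computed in time $f(n,s)\,L^{n2^{n-1}+O(1)}$.
- (b) For each fixed $s\ge1$, deciding whether $F_s(a)\ge K$ is W[1]-hard with parameter $n$. It is NP-hard on instances with $n=O(\log L)$.
- (c) Under ETH there is $c>0$ such that $\omega_s(n)\ge c\,2^{n/4}$ for all $s$ and all large $n$.

In particular, $\omega_s(n)=2^{\Theta(n)}$ under ETH.

The lower bounds pass to the other two quantities studied in [AHL]. The $s$-covering radius of a suitable simplex equals $F_s(a)+\sum a_i$ [K2, AFH]. The diagonal $s$-Frobenius number of the one-row matrix $a$ equals $F_s(a)/\sum a_i$ whenever $F_s(a)\ge0$.

For (PIP) we determine the exponent up to a factor $O(d)$.

**Theorem 2.**

- (a) A sentence (PIP) of encoding length $N$ can be decided in time $f(d,d')\,N^{O(d2^d)}$.
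- (b) Already for $d'=1$, deciding whether it is false is W[1]-hard with parameter $d$. Under ETH there is $c>0$ such that, for every large $d$, this case cannot be decided in time $O(N^{c2^d})$.

The next theorem needs no complexity assumption. A *$D$-cell* is the set of first coordinates of the integer points of a convex subset of $\mathbb R^D$.

**Theorem 3.**

- (a) $G_s(a)$ is a union of at most $f(n,s)L^{n2^{n-1}}$ $D$-cells, with $D\le f(n,s)$.
- (b) There is $c>0$ with the following property. For all large $n$ and all $s$ and $D$, there are instances with at most $n$ coins and arbitrarily large $L$ for which $G_s(a)$ is not a union of fewer than $L^{c2^{n/4}}$ $D$-cells.

Nguyen and Pak [NP2] proved that finding the last integer dilate of a polytope in $\mathbb R^6$ with fewer than $s$ lattice points is NP-hard when $s$ is part of the input. They asked whether the $s$-Frobenius problem is likewise NP-hard in fixed dimension.

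**Theorem 4.** There is a constant $n_0$ such that the following problem is NP-complete: given at most $n_0$ coins and integers $s,K$ in binary, decide whether $F_s(a)\ge K$.

### Methods and credit

The algorithm rests on Proposition 7. It says that fewer than $2^d$ reduced lattice bases, taken from a short list independent of $b$, certify that $Ax\le b$ has few integer solutions. Rounding in reduced bases follows Lenstra and Kannan. Sorting points by the dyadic size of their slacks goes back to Hayes and Larman [HL]. Averaging within residue classes is classical in connection with Doignon's theorem [Doi] and is used algorithmically in [DER]. Here we average affine subspaces rather than points.

For the lower bounds, we store $k$ independent choices in the digits of one integer and check all of them with $4\log_2k+O(1)$ coins. Storing data in a continued fraction is an idea of Nguyen and Pak [NP1], as is encoding a squared quadratic by a lattice point count [NP2]. Addressing $k$ objects with $O(\log k)$ integer variables appears in [KLMPS, JOP]. Theorem 3(b) uses the midpoint argument of [LVZ].

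### Results used

1. A linear function can be optimized over the integer points of a rational polyhedron in $\mathbb R^g$ in time $f(g)\cdot\mathrm{size}^{O(1)}$ [Len]. For fixed $g$, the integer points of a rational polytope can be counted in polynomial time [Bar].
2. For a rational lattice $\Lambda$ of rank $d$, a basis with $\prod|v_i|\le2^{d(d-1)/4}\det\Lambda$ can be found in polynomial time [LLL].
3. A system of linear inequalities in $d$ variables with no integer solution has a subsystem of at most $2^d$ inequalities with no integer solution [Doi].
4. A feasible integer program has a solution of polynomial size. Hermite and Smith normal forms can be computed in polynomial time [Sch].
5. Clique is W[1]-hard [DF]. Under ETH there is $\delta>0$ such that 3-SAT with $v$ variables and clauses in total cannot be solved in time $O(2^{\delta v})$ [IPZ].
6. Given positive integers $\alpha,\beta,\gamma$, deciding whether $\alpha u^2+\beta v=\gamma$ has a solution in positive integers is NP-complete ([MA]; [GJ, AN8]).

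We also use Schur's bound, which gives $F_1(a)<4^L$. Since $(s-1)a_1a_2$ has at least $s$ representations, it follows that

$$F_s(a)<s4^L.\tag{1}$$

## 2. The algorithm

All upper bounds follow from one statement. Write $\langle A\rangle$ for the encoding length of $A$.

**Theorem 5.** Let $A\in\mathbb Z^{m\times d}$ have rank $d\ge1$, and let $s,\ell\ge1$. One can list at most $f(m,s)(\ell+1)^{d2^d}$ rational polyhedra in $\mathbb R^m\times\mathbb R^g$, where $g\le f(m,s)$, each in time $f(m,s)(\langle A\rangle+\ell)^{O(1)}$, with the following property. Let $Z$ be the set of $b\in\mathbb Z^m$ that extend to an integer point of a listed polyhedron.

- (i) If $Ax\le b$ has fewer than $s$ integer solutions, then $b\in Z$.
- (ii) If $b\in Z$, then $Ax\le b$ has fewer than $s$ integer solutions with all slacks less than $2^\ell$.

### 2.1. Frames

Let $A_i$ denote the rows of $A$. For $b\in\mathbb Z^m$ put

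$$u_i(x)=b_i+1-A_ix,\qquad P_b=\{x\in\mathbb R^d:1\le u_i(x)\le2^\ell\text{ for all }i\}.$$

An integer point $z$ satisfies $Az\le b$ exactly when all $u_i(z)>0$. The integer points of $P_b$ are the solutions counted in (ii).

A *frame* $\sigma$ consists of a set $J$ indexing $d$ linearly independent rows, together with numbers $\sigma_j\in\{1,2,4,\dots,2^\ell\}$ for $j\in J$. There are at most $2^m(\ell+1)^d$ frames. A frame defines two norms,

$$\|v\|_\sigma=\sum_{j\in J}\frac{|A_jv|}{\sigma_j},\qquad |v|_\sigma=\Big(\sum_{j\in J}\frac{|A_jv|^2}{\sigma_j^2}\Big)^{1/2},$$

which satisfy $|v|_\sigma\le\|v\|_\sigma\le d|v|_\sigma$.

For each frame, compute an LLL-reduced basis $v_1,\dots,v_d$ of $\mathbb Z^d$ for $|\cdot|_\sigma$. Let $\psi_1,\dots,\psi_d$ be the dual basis of integer row vectors. Cramer's rule and Hadamard's inequality give

$$|\psi_iv|\,|v_i|_\sigma\le2^{d^2}|v|_\sigma\qquad(v\in\mathbb R^d).$$

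Call $v_i$ *short* if $\|v_i\|_\sigma\le1/(d+2s)$, and let $W_\sigma$ be the real span of the short basis vectors. Let $\Psi_\sigma$ be the matrix whose rows are the $\psi_i$ with $v_i$ not short. Then $W_\sigma=\ker\Psi_\sigma$, and

$$\|\Psi_\sigma v\|_\infty\le\gamma\|v\|_\sigma,\qquad\text{where }\gamma=d(d+2s)2^{d^2}.\tag{2}$$

Neither $W_\sigma$ nor $\Psi_\sigma$ depends on $b$.

**Lemma 6.** Suppose $Ax\le b$ has fewer than $s$ integer solutions. Let $V\ne0$ be a subspace and let $x\in P_b\cap(\mathbb Z^d+V)$. Then some frame $\sigma$ satisfies $V\not\subseteq W_\sigma$ and $u_j(x)\le\sigma_j$ for all $j\in J$.

*Proof.* For every row $i$, let $\sigma_i$ be the power of two with $\sigma_i/2<u_i(x)\le\sigma_i$. Choose $J$ to maximize $|\det(A_j/\sigma_j)_{j\in J}|$. This defines a frame. By Cramer's rule, every $A_i/\sigma_i$ is a combination of the rows $A_j/\sigma_j$, $j\in J$, with coefficients in $[-1,1]$. Hence $|A_iv|\le\sigma_i\|v\|_\sigma$ for all $i$ and $v$.

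Suppose $V\subseteq W_\sigma$. Then a short basis vector $v$ exists, and $x\in\mathbb Z^d+W_\sigma$. Rounding the coefficients of the short vectors gives $z\in\mathbb Z^d$ with $\|x-z\|_\sigma\le d/(2(d+2s))$. The $s$ points $z+jv$, $0\le j<s$, lie within $\|\cdot\|_\sigma$-distance $1/2$ of $x$. Therefore

$$u_i(z+jv)\ge u_i(x)-\sigma_i/2>0\quad\text{for all }i.$$

These are $s$ integer solutions, a contradiction. ∎

### 2.2. Fewer than $2^d$ frames suffice

Put $C=2^{m+d+1}$ and

$$\lambda_\sigma(x)=\sum_{j\in J}u_j(x)/\sigma_j.$$

This function is affine in $x$ and positive on $P_b$. For a set $\Sigma$ of frames and $x\in P_b$, let

$$W_\Sigma(x)=\bigcap\{W_\sigma:\sigma\in\Sigma,\ \lambda_\sigma(x)\le C\},$$

where an empty intersection is $\mathbb R^d$. Call $x\in P_b$ a *candidate* if $x\in\mathbb Z^d+W_\Sigma(x)$. Every integer point of $P_b$ is a candidate.

**Proposition 7.** If $Ax\le b$ has fewer than $s$ integer solutions, there is a set $\Sigma$ of at most $2^d-1$ frames such that $W_\Sigma(x)=0$ for every candidate $x$.

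*Proof.* A *pair* $(x,V)$ consists of a nonzero rational subspace $V$ and a point $x\in P_b\cap(\mathbb Z^d+V)$. Its dimension is $\dim V$. Its *parity set* is the image of $(x+V)\cap\mathbb Z^d$ in $(\mathbb Z/2)^d$. Since $V\cap\mathbb Z^d$ is a direct summand of $\mathbb Z^d$, the parity set has exactly $2^{\dim V}$ elements.

Call the pair *alive* for $\Sigma$ if

$$\lambda_\sigma(x)>2^{-\dim V}C\quad\text{for every }\sigma\in\Sigma\text{ with }V\not\subseteq W_\sigma.$$

Enlarging $\Sigma$ can only shrink the set of alive pairs. If $x$ is a candidate with $W_\Sigma(x)\ne0$, then $(x,W_\Sigma(x))$ is alive, because $W_\Sigma(x)\not\subseteq W_\sigma$ implies $\lambda_\sigma(x)>C$. So it suffices to find $\Sigma$ with no alive pair.

Let $\Pi(x)=\prod_{i=1}^m u_i(x)$, which is positive and bounded on $P_b$. Start with $\Sigma=\emptyset$ and repeat the following step while an alive pair exists.

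> Let $k$ be the largest dimension of an alive pair. Choose an alive pair $(x,V)$ of dimension $k$ for which $\Pi(x)$ is at least half the supremum over all such pairs. Add to $\Sigma$ the frame $\sigma$ that Lemma 6 gives for $(x,V)$.

*Claim.* After this step, no pair of dimension $k$ whose parity set meets that of $(x,V)$ is alive.

Let $(x',V')$ be a pair of dimension $k$ whose parity set meets that of $(x,V)$. We may assume that it was alive before the step. Choose integer points $z\in x+V$ and $z'\in x'+V'$ that are congruent modulo 2, and put $y=(x+x')/2$. Then $y\in P_b$ and $y\in(z+z')/2+V+V'$. So $(y,V+V')$ is a pair.

We check that this pair was alive before the step. Let $\tau$ be an earlier frame with $V+V'\not\subseteq W_\tau$.

- If $V=V'$, then $\lambda_\tau$ exceeds $2^{-k}C$ at both $x$ and $x'$, and hence at $y$.
- If $V\ne V'$, then $\lambda_\tau$ exceeds $2^{-k}C$ at one of $x,x'$ and is positive at the other. Hence $\lambda_\tau(y)>2^{-k-1}C\ge2^{-\dim(V+V')}C$.

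Maximality of $k$ now forces $V=V'$, and the choice of $x$ gives $\Pi(y)\le2\Pi(x)$. Consequently

$$\lambda_\sigma(x')\le\sum_{i=1}^m\frac{u_i(x')}{u_i(x)}\le\prod_{i=1}^m\Big(1+\frac{u_i(x')}{u_i(x)}\Big)=\frac{2^m\Pi(y)}{\Pi(x)}\le2^{m+1}\le2^{-k}C.$$

Since $V'=V\not\subseteq W_\sigma$, the pair $(x',V')$ is no longer alive. This proves the claim.

The chosen pairs of dimension $k$ therefore have pairwise disjoint parity sets, so there are at most $2^{d-k}$ of them. The process stops after at most $\sum_{k=1}^d2^{d-k}=2^d-1$ steps. ∎

### 2.3. Proof of Theorem 5

Enumerate all sets $\Sigma$ of fewer than $2^d$ frames. There are at most $f(m)(\ell+1)^{d2^d}$ of them. Fix one, and regard $b$ as a variable.

For $\sigma\in\Sigma$, let $o_\sigma$ be the point with $u_j(o_\sigma)=0$ for all $j\in J$. It is an affine function of $b$, and $\lambda_\sigma(x)=\|x-o_\sigma\|_\sigma$ on $P_b$. Introduce integer variables

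$$y_\sigma=\lfloor\Psi_\sigma o_\sigma\rfloor,$$

which are determined from $b$ by linear inequalities.

For $I\subseteq\Sigma$, form $\Psi_I$ and $y_I$ by stacking the $\Psi_\sigma$ and the $y_\sigma$ with $\sigma\in I$. A *label* $(I,e)$ consists of such a set $I$ and an integer vector $e$, of the same length as $y_I$, with $\|e\|_\infty\le\gamma C+1$. There are at most $f(m,s)$ labels. A label is *active* if both of the following hold.

- **(A)** $y_I+e\in\Psi_I\mathbb Z^d$.
- **(B)** Some real $x\in P_b$ satisfies $\Psi_Ix=y_I+e$ and $I=\{\sigma\in\Sigma:\lambda_\sigma(x)\le C\}$.

We call such an $x$ a *witness* of the label. It satisfies $W_\Sigma(x)=\ker\Psi_I$, so by (A) it is a candidate. Conversely, every candidate $x$ witnesses exactly one active label. Indeed, $x$ determines $I$ and the integer vector $e=\Psi_Ix-y_I$, and (2) gives $\|e\|_\infty\le\gamma C+1$.

If an active label has $\ker\Psi_I=0$, its witness is unique and integral. So when all active labels have trivial kernel, they correspond bijectively to the integer points of $P_b$.

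Say that $\Sigma$ *accepts* $b$ if all active labels have trivial kernel and fewer than $s$ labels are active. Let $Z$ be the set of $b$ accepted by some $\Sigma$. The bijection proves (ii). Together with Proposition 7, it also proves (i).

It remains to describe acceptance by polyhedra. By the Smith normal form, (A) is a conjunction of linear equations and congruences in $y$. By Fourier–Motzkin elimination of $x$, (B) is a conjunction of weak and strict linear inequalities in $(b,y)$. Acceptance is therefore a Boolean combination of at most $f(m,s)$ such conditions, computable in time $f(m,s)(\langle A\rangle+\ell)^{O(1)}$.

For each congruence, introduce the quotient and remainder as further integer variables, determined by linear constraints. The congruence becomes the statement that the remainder is zero. Now pass to disjunctive normal form. All remaining variables are integral, so strict inequalities can be made weak after clearing denominators. Each of the at most $f(m,s)$ conjunctions, together with the constraints defining the auxiliary variables, gives one polyhedron. ∎

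### 2.4. Proofs of the upper bounds

**Theorems 1(a) and 3(a).** Compute $x_0\in\mathbb Z^n$ with $a\cdot x_0=1$. Compute also $A\in\mathbb Z^{n\times(n-1)}$ whose columns form a basis of $\{z\in\mathbb Z^n:a\cdot z=0\}$. The representations of $t$ are exactly the slack vectors of the integer solutions of $Ax\le tx_0$.

Apply Theorem 5 with $d=n-1$ and $\ell=2L+s$. By (1), we have $G_s(a)\subseteq[0,2^\ell)$. A representation of $t<2^\ell$ has all coordinates less than $2^\ell$. Hence

$$G_s(a)=\{t\in\mathbb N:t<2^\ell,\ tx_0\in Z\}.$$

Substituting $b=tx_0$ and $0\le t\le2^\ell-1$ into the listed polyhedra proves Theorem 3(a). Maximizing $t$ over each of them with Lenstra's algorithm proves Theorem 1(a). If none contains an integer point, then $F_s(a)=-1$. ∎

**Theorem 2(a).** If $A=0$, solve one integer program in $t$ for each row. Otherwise, using the Hermite normal form and decreasing $d$, assume that $A$ has rank $d$.

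Since $\mathcal Q$ is bounded, we can choose $\ell=N^{O(1)}$ such that, for every $t\in\mathcal Q\cap\mathbb Z^{d'}$, the system either has no integer solution or has one with all slacks less than $2^\ell$.

By Doignon's theorem, an infeasible system has an infeasible subsystem of rank $d$ with at most $2^d+d$ rows. Apply Theorem 5 with $s=1$ to each of the $N^{O(2^d)}$ subsystems of this rank and size. By (i) and (ii), a value $t$ is a counterexample exactly when, for some subsystem, the corresponding part of $A't+c$ lies in its set $Z$. Lenstra's algorithm tests this, together with $t\in\mathcal Q$, for each listed polyhedron. ∎

## 3. From integer programs to coins

A *bounded system* is a system of integral linear equations in variables $x_1,\dots,x_n\in\mathbb N$, supplied with a bound on all coordinates of its solutions. Its *profile* $R(t)$ is the number of solutions with $x_1=t$.

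The next lemma turns a quantifier over $t$ into a Frobenius problem at the cost of four coins.

**Lemma 8.** Given a bounded system in $n$ variables and integers $T,s\ge1$ in binary, one can compute in polynomial time a vector $a$ of $n+4$ distinct coins, all at least $T$, and positive integers $K,Q$ such that:

- (i) $\rho_a(K+Qt)=R(t)$ for $0\le t<T$;
- (ii) $F_s(a)\ge K$ if and only if $R(t)<s$ for some $0\le t<T$.

*Proof.* *Step 1: one equation.* This is a standard aggregation. Write the equations as $C_jx=c_j$ for $0\le j<m$, where $m\ge1$. Let $\Delta\ge1$ bound the absolute values of their data, and let $H\ge1$ bound the solutions. Add a variable $x_{n+1}$ and the equation

$$\sum_{i=1}^{n+1}(n+2-i)x_i=S,\qquad S=(n+1)^2H.$$

Every solution extends uniquely. Put $D=\Delta(2S+2)+1$ and $C_{j,n+1}=0$, and define

$$w_i=(n+2-i)D^m+\sum_{j<m}C_{ji}D^j,\qquad W=SD^m+\sum_{j<m}c_jD^j.$$

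Each sum over $j$ has absolute value less than $D^m/2$. So the $w_i$ are distinct and exceed $D^m/2>1$. Any $x\in\mathbb N^{n+1}$ with $w\cdot x=W$ therefore has $\sum x_i\le2S+1$, and hence $|C_jx-c_j|<D$ for all $j$.

Reducing $w\cdot x=W$ successively modulo $D,D^2,\dots,D^m$ shows that the original equations hold. The added equation then holds as well. Thus the single equation $w\cdot x=W$ has profile $R$.

*Step 2: the coins.* Put

$$Q=W+1,\qquad M=1+QT\big(W+s(T+1)\big),\qquad K=MW,$$

and take the coins

$$Mw_1+Q,\quad Mw_2,\ \dots,\ Mw_{n+1},\quad M+QT,\quad QT,\quad Q(T+1).$$

They are distinct because $M>Q(T+1)$ and the $w_i$ are distinct and at least 2. The last three have greatest common divisor 1, because $M\equiv1\pmod Q$. With multiplicities $(x,y,z,z')$, the total value is

$$M(w\cdot x+y)+Q\big(x_1+Ty+Tz+(T+1)z'\big).\tag{3}$$

Suppose (3) equals $MW+Qt$ with $0\le t<T$. Then $w\cdot x+y\equiv W\pmod Q$. Since $Qt<M$, we also have $w\cdot x+y\le W<Q$. Hence $w\cdot x+y=W$, and the second bracket in (3) equals $t$. As $t<T$, this forces $y=z=z'=0$ and $x_1=t$. This proves (i), and with it the "if" direction of (ii).

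Now suppose $R(t)\ge s$ for all $0\le t<T$, and let $b\ge K$. Write $b=Mj+Qt$ with $0\le j\le W$ and $t\in\mathbb Z$.

If $j=W$, then $t\ge0$. Adding copies of the coin $QT$ to the representations of $K+Q(t\bmod T)$ gives at least $s$ representations of $b$.

If $j<W$, then $Qt\ge M$, so $u=t-Tj$ is at least $sT(T+1)$. Take $x=0$ and $y=j$. There are $s$ integers $z'\in[0,sT)$ with $z'\equiv u\pmod T$, and each gives a nonnegative solution of $Tz+(T+1)z'=u$.

In both cases $\rho_a(b)\ge s$. Hence $F_s(a)<K$. ∎

We also need the usual linearization of formulas, in a form that preserves the number of solutions.

**Lemma 9.** Let $\varphi(x_1,\dots,x_g)$ be a Boolean combination of integral linear inequalities, with $h$ inequalities and connectives in total. Given $\varphi$ and $U$, one can compute in polynomial time a bounded system in $O(g+h)$ variables whose solutions project bijectively onto $\{x\in\{0,\dots,U\}^g:\varphi(x)\}$.

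*Proof.* Impose $x_i\le U$. For an inequality $\eta(x)\ge0$, choose an integer $H$ with $|\eta|<H$ on the box. Add a variable $\epsilon\in\{0,1\}$ with

$$-H(1-\epsilon)\le\eta(x)\le H\epsilon-1.$$

This forces $\epsilon$ to equal the truth value of the inequality. Treat conjunction, disjunction and negation in the same way, as the inequalities $\epsilon_1+\epsilon_2\ge2$, $\epsilon_1+\epsilon_2\ge1$ and $-\epsilon_1\ge0$. Require the final truth value to be 1, and add slack variables. Every new variable is bounded and is determined by $x$. ∎

## 4. Checking $k$ choices with $O(\log k)$ variables

We first store a list of residues in one rational number. Here $\|\xi\|$ is the distance from $\xi$ to the nearest integer.

**Lemma 10.** Given $p\ge2$ and integers $e_1,\dots,e_h$ coprime to $p$, one can compute in polynomial time a rational $\alpha\in(0,1)$ and integers $q_1,\dots,q_h$ such that

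$$Y:=\{q\ge2:\ \|q\alpha\|<\|q'\alpha\|\text{ for all }1\le q'<q\}=\{q_1,\dots,q_h\},$$

with $q_j\equiv e_j\pmod p$ and $q_{j+1}\ge3q_j$.

*Proof.* Let $q_{-1}=0$ and $q_0=1$. Inductively, $q_{j-1}$ is a unit modulo $p$. So we can choose $c_j\in\{3,\dots,p+2\}$ with

$$q_j:=c_jq_{j-1}+q_{j-2}\equiv e_j\pmod p.$$

Then $q_h\le(p+3)^h$. Let $\alpha=[0;c_1,\dots,c_h]$, with convergents $p_j/q_j$. The errors $\theta_j=q_j\alpha-p_j$ alternate in sign and satisfy $1/3\ge|\theta_0|>\dots>|\theta_h|=0$. In particular, $\|q_j\alpha\|=|\theta_j|$.

We recall Lagrange's argument that $\|q\alpha\|\ge|\theta_j|$ for $1\le q<q_{j+1}$. For any integer $z$, we can write $(q,z)=\lambda(q_j,p_j)+\mu(q_{j+1},p_{j+1})$ with integers $\lambda,\mu$. The range of $q$ forces $\lambda\ne0$ and $\lambda\mu\le0$. Hence $|q\alpha-z|=|\lambda\theta_j|+|\mu\theta_{j+1}|\ge|\theta_j|$.

It follows that $q_{j+1}\in Y$ and that no integer strictly between $q_j$ and $q_{j+1}$ lies in $Y$. No $q>q_h$ lies in $Y$, because $\theta_h=0$. ∎

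In addition to the data of Lemma 10, fix $k=2^r\ge2$ and an integer $0\le\tau<p$. Put

$$B=2pq_h+1,\qquad T=B^k.$$

Call an integer $t\in[0,T)$ *good* if all its $k$ digits in base $B$ lie in $Y$ and $t\equiv\tau\pmod p$. Otherwise call it *bad*. Since $B\equiv1\pmod p$, every $t$ is congruent to the sum of its digits. Therefore

$$\text{a good }t\text{ exists}\iff e_{j_1}+\dots+e_{j_k}\equiv\tau\pmod p\ \text{ for some }j_1,\dots,j_k.\tag{4}$$

**Proposition 11.** There is an absolute constant $n_1$ with the following property. Given these data and $s\ge1$, with $k$ in unary, one can compute in polynomial time:

- (a) a vector $a$ of at most $4r+n_1$ coins, all at least $T$, and positive integers $K,Q$, such that $F_s(a)\ge K$ exactly when a good $t$ exists, and such that for $0\le t<T$,
$$K+Qt\in G_s(a)\iff t\text{ is good};$$
- (b) a sentence (PIP) with $d'=1$ and $d\le r+n_1$ that is false exactly when a good $t$ exists.

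*Proof.* *Testing one digit.* An integer $q\ge0$ lies outside $Y$ exactly when there are $q',z,z'\in\{0,\dots,q\}$ with

$$q\le1\quad\text{or}\quad\Big(1\le q'<q\ \text{ and }\ |q'\alpha-z'|\le|q\alpha-z|\le\tfrac12\Big).\tag{5}$$

Let $U=B^{2k}$. Let $\varphi$ be the following formula in the variables $t,t',q,q',z,z',\xi_1,\dots,\xi_4\in\{0,\dots,U\}$:

$$t'=\xi_1+B^{k-1}q+B^k\xi_2,\qquad \xi_1<B^{k-1},\qquad q<B,$$

$$t=p\xi_3+\xi_4,\qquad\xi_4<p,\qquad\big(\xi_4\ne\tau\ \text{ or (5)}\big).$$

If $t<T$ and $t'=B^it$ with $0\le i<k$, the first line forces $q$ to be the digit of $t$ in position $k-1-i$. So $t$ is bad exactly when $\varphi$ can be satisfied with $t'=B^it$ for some $0\le i<k$.

The formula has a constant number of variables, inequalities and connectives. Lemma 9 converts it into a bounded system $\mathcal S$ with a constant number of variables. It remains to enforce $t'\in\{t,Bt,\dots,B^{k-1}t\}$.

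*Part (a).* For $0\le j<r$, add four variables $v_j,\bar v_j,w_j,\bar w_j\in\mathbb N$ with

$$U(v_j+\bar v_j)+(U+1)(w_j+\bar w_j)=U(U+1).$$

This says that $(v_j+\bar v_j,\ w_j+\bar w_j)$ is either $(U+1,0)$ or $(0,U)$. So one of $v_j,w_j$ is zero, and the other can take any value in $\{0,\dots,U\}$.

Using the abbreviations $t_0=t$ and $t_{j+1}=v_j+B^{2^j}w_j$, add the equations

$$v_j+w_j=t_j\quad(0\le j<r),\qquad t_r=t'.$$

They force $t_{j+1}\in\{t_j,B^{2^j}t_j\}$. For $t<T$ every sequence of choices is possible, since all intermediate values are at most $B^{k-1}t\le U$. So the possible values of $t'$ are exactly the numbers $B^it$ with $0\le i<k$.

Finally, add two variables whose sum is $s-1$. This multiplies the profile by $s$. We obtain a bounded system in $4r+O(1)$ variables with $R(t)=0$ for good $t$ and $R(t)\ge s$ for bad $t$. Apply Lemma 8.

*Part (b).* Instead, add to $\mathcal S$ a vector $\epsilon\in\{0,1\}^r$. Let $d_i(\epsilon)$ be its Hamming distance from the binary expansion of $i$, which is an affine function of $\epsilon$. Impose

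$$|t'-B^it|\le U\,d_i(\epsilon)\qquad(0\le i<k).$$

For $t<T$, these inequalities say exactly that $t'=B^it$ for the index $i$ encoded by $\epsilon$. The required sentence asserts that this system has an integer solution for every integer $t\in[0,T-1]$. ∎

## 5. Proofs of the lower bounds

### Theorems 1(b), 1(c) and 2(b)

The problem $k$-SUM asks, for nonempty finite sets $E_1,\dots,E_k\subset\mathbb N$ and $\tau_0\in\mathbb N$, whether $\tau_0\in E_1+\dots+E_k$. By appending copies of $\{0\}$, assume $k=2^r\ge2$.

Let $\Gamma=1+\tau_0+k\max\bigcup_iE_i$. List as $e_1,\dots,e_h$ all numbers $e+\Gamma(k+1)^{i-1}$ with $e\in E_i$, and put

$$\tau=\tau_0+\Gamma\sum_{i=1}^k(k+1)^{i-1},\qquad p=1+k\tau e_1\cdots e_h.$$

By uniqueness of base-$(k+1)$ expansions, a sum of $k$ listed numbers equals $\tau$ exactly when it uses one element of each $E_i$ and these elements sum to $\tau_0$. The modulus $p$ is coprime to each $e_j$. It also exceeds $\tau$ and every sum of $k$ listed numbers.

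By (4) and Proposition 11, $k$-SUM therefore reduces in polynomial time to each of the following:

- deciding $F_s(a)\ge K$ with $4\log_2k+O(1)$ coins;
- deciding falsity of (PIP) with $d'=1$ and $d=\log_2k+O(1)$.

*W[1]-hardness.* We recall the standard reduction from $\kappa$-Clique, in a graph on $\{1,\dots,N\}$ with at least one edge. Use vectors indexed by ordered pairs $(i,j)$ of distinct elements of $\{1,\dots,\kappa\}$.

- For each $i$, form a set with one vector for each vertex $u$. It has $N-u$ in all coordinates $(i,\cdot)$ and zeros elsewhere.
- For each $i<j$, form a set with one vector for each ordered edge $(u,v)$. It has $u$ in coordinate $(i,j)$, $v$ in coordinate $(j,i)$, and zeros elsewhere.

A choice of one vector from each set sums to $(N,\dots,N)$ exactly when it describes a clique. Reading the vectors in base $2N+1$ gives an instance of $k$-SUM with $k=\kappa+\binom\kappa2$.

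*NP-hardness with few coins.* Subset Sum with $k$ items is $k$-SUM with two-element sets. Our coins are at least $B^k$, so $L\ge k$ and $n=O(\log L)$.

*The ETH bounds.* Fix $k=2^r$. The textbook reduction turns a 3-SAT formula with $v$ variables and clauses in total into a Subset Sum instance with $2v$ numbers of $O(v)$ bits. Split these numbers evenly into $k$ groups, and let $E_i$ be the set of subset sums of group $i$.

This $k$-SUM instance has size $2^{2v/k}v^{O(1)}$. So for an absolute constant $C_0$, the entire reduction has running time and output length $O(2^{C_0v/k})$.

An algorithm with exponent $\omega$ for the resulting instances would solve 3-SAT in time $O(2^{C_0(\omega+1)v/k})$. Under ETH, therefore,

$$\omega+1\ge\delta k/C_0.$$

Taking $r=\lfloor(n-n_1)/4\rfloor$ proves Theorem 1(c). Taking $r=d-n_1$ completes the proof of Theorem 2(b). ∎

### Theorem 3(b)

Let $r=\lfloor(n-n_1)/4\rfloor$ and $k=2^r$. Apply Proposition 11(a) with $p=2$, $\tau=0$ and $e_1=\dots=e_h=1$. The base $B$ and all elements of $Y$ are odd, and $k$ is even. So all $h^k$ numbers with $k$ digits from $Y$ are even, and these are exactly the good numbers.

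The midpoint of two distinct good numbers is bad. To see this, suppose $t+t'=2t''$ with all three good. Since $B>2q_h$, there are no carries, so the digits satisfy $q+q'=2q''$ in each position. Consecutive elements of $Y$ have ratio at least 3, which forces $q=q'$. Hence $t=t'$.

Now consider a $D$-cell contained in $G_s(a)$. Suppose it contains more than $2^D$ numbers $K+Qt$ with $t$ good. Then two of them lift to integer points of the underlying convex set that are congruent modulo 2. Their midpoint shows that the cell contains $K+Qt''$ for a bad $t''$, contrary to Proposition 11(a).

So at least $h^k/2^D$ cells are needed. The construction takes polynomial time, so for fixed $k,s$ and large $h$ we have $L\le h^{C_1}$ with $C_1$ absolute. Also $L\to\infty$ as $h\to\infty$. For large $h$,

$$h^k/2^D\ge h^{k/2}\ge L^{k/(2C_1)},$$

and $k=\Omega(2^{n/4})$. ∎

## 6. Proof of Theorem 4

The problem is in NP. A certificate is an integer $b\ge K$ with $\rho_a(b)<s$. It has polynomial size by (1), and Barvinok's algorithm verifies it.

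For hardness, take an equation $\alpha u^2+\beta v=\gamma$. Any solution in positive integers has $u,v\le\gamma$. Write $[j]=\{1,\dots,j\}$, and for $u,v\in[\gamma]$ define

$$\Omega=[(\alpha+\beta)\gamma]\times[\gamma+1],\qquad X_{u,v}=\big([\alpha u]\times[u]\big)\cup\big([\beta v]\times\{\gamma+1\}\big).$$

Then $X_{u,v}\subseteq\Omega$ and $|X_{u,v}|=\alpha u^2+\beta v$.

Consider the formula in $t,u,v\in\mathbb N$ and $\xi,\xi'\in\mathbb N^2$ which says that $u,v\in[\gamma]$, that $t=(u-1)+\gamma(v-1)$, and that

$$\big(\xi\in X_{u,v}\text{ and }\xi'\in X_{u,v}\big)\quad\text{or}\quad\big(\xi\in\Omega\setminus X_{u,v}\text{ and }\xi'\in[2\gamma]\times\{1\}\big).$$

It has seven variables, each at most $(\alpha+\beta)\gamma^2$ in any solution, and a constant number of linear inequalities. Lemma 9 turns it into a bounded system with a constant number of variables.

The integers $t\in[0,\gamma^2)$ correspond bijectively to the pairs $(u,v)\in[\gamma]^2$, and

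$$R(t)=|X_{u,v}|^2+2\gamma\big(|\Omega|-|X_{u,v}|\big)=(\alpha u^2+\beta v-\gamma)^2+2\gamma|\Omega|-\gamma^2.$$

Put $T=\gamma^2$ and $s=2\gamma|\Omega|-\gamma^2+1$. The equation is solvable exactly when $R(t)<s$ for some $0\le t<T$. By Lemma 8, this is equivalent to $F_s(a)\ge K$ for an instance with a constant number of coins. ∎

## 7. What remains open

The function $f$ in Theorem 5 is very large. The algorithm lowers the degree of the polynomial in Kannan's bound, but it is not meant to be practical. For the Frobenius problem, the base of the exponential in $\omega_s(n)$ lies between $2^{1/4}$ and $2$ under ETH, and I have not determined it. The least possible $n_0$ in Theorem 4 is also undetermined.
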